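\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Le}{\mathrm{L}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

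\title[Boundedness without structure conditions]{Local boundedness for minimizers of linear growth functionals without structure conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35B65, 35J60, 49N60, 49Q20}
\keywords{Functionals of linear growth, local boundedness, singular minimizers, functions of bounded variation, functions of bounded deformation.}

\begin{abstract}
We prove that vector-valued minimizers of convex linear growth functionals are locally bounded in dimensions $n\le 3$ if the integrand is elliptic in the non-radial directions. No symmetry or maximum principle is required. For integrands of mean curvature type, minimizers are continuous if $n\le3$, and their singular sets have dimension at most $n-2$ for all $n$. If $n\geq4$, minimizers belong to $\Le^q_{\loc}$ for $q<n/(n-3)$, and examples show that this range is sharp up to the endpoint. We also show that $\mu$-ellipticity alone implies boundedness precisely if $n=2$ and $\mu\le2$, and we construct unbounded $\BD$-minimizers.
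\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
Let $\Omega\subset\R^n$ be open, $n\ge2$. We study the interior regularity of relaxed minimizers of
\[
F[u;\Omega]:=\int_\Omega f(\nabla u)\dif x,\qquad u\colon\Omega\to\R^N,
\]
and of the corresponding functionals of the symmetric gradient $\varepsilon(u)$. Throughout, $f$ is of class $\C^2$, and there are $\gamma,\Gamma,\Lambda>0$ such that, for all $z$ and $\xi$,
\begin{equation}\label{eq:growth}
\gamma|z|\le f(z)\le\Gamma(1+|z|),\qquad
0\le\langle\nabla^2f(z)\xi,\xi\rangle\le\Lambda\frac{|\xi|^2}{\sqrt{1+|z|^2}}.
\end{equation}

A large part of the regularity theory for such functionals concerns \emph{locally bounded} minimizers. This is so for the higher gradient integrability results of \textsc{Bildhauer} \cite{Bil} and \textsc{Beck \& Schmidt} \cite{BS} on $\BV$, and for those of \textsc{Beck, Eitler \& Gmeineder} \cite{BEG} on $\BD$. Boundedness holds for scalar problems. For systems it is obtained from structure conditions such as $f(z)=g(|z|)$, which give access to truncation arguments and maximum principles; see \cite{BS,BF,BFMZ}. Otherwise it is usually assumed.

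The present paper asks when boundedness follows from ellipticity alone. For full gradients we give a sharp answer for both natural notions of ellipticity. In particular, structure conditions turn out to be unnecessary in the physical dimension $n=3$ for all integrands that are as elliptic as the area integrand.

\subsection{Relaxations and local minimizers}
For $u\in\BV_{\loc}(\Omega;\R^N)$ with $\D u=\nabla u\,\mathcal L^n+\D^su$ and $U\Subset\Omega$, put
\[
f(\D u)(U):=\int_Uf(\nabla u)\dif x+\int_Uf^\infty\Big(\frac{\mathrm d\D^su}{\mathrm d|\D^su|}\Big)\dif|\D^su|,\qquad f^\infty(z):=\lim_{t\to\infty}\frac{f(tz)}t .
\]

\begin{definition}
A map $u\in\BV_{\loc}(\Omega;\R^N)$ is a \emph{local $\BV$-minimizer} if $f(\D u)(U)\le f(\D v)(U)$ whenever $U\Subset\Omega$ is open and $v-u\in\BV(\Omega;\R^N)$ has compact support in $U$. \emph{Local $\BD$-minimizers} for integrands on $\R^{n\times n}_{\sym}$ are defined in the same way, with the distributional symmetric gradient in place of $\D u$.
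\end{definition}

Every minimizer of the relaxed Dirichlet problem is a local minimizer. The \emph{singular set} $\Sigma_u$ consists of the points having no neighbourhood in which $u$ is of class $\C^{1,\beta}$ for all $\beta<1$.

\subsection{Ellipticity and previous results}
Let $\lambda>0$ and $\mu>1$. An integrand with \eqref{eq:growth} is called \emph{$\mu$-elliptic} if
\begin{equation}\label{eq:mu}
\langle\nabla^2f(z)\xi,\xi\rangle\ge\lambda(1+|z|^2)^{-\mu/2}|\xi|^2\qquad\text{for all }z,\xi .
\end{equation}
Linear growth forces a strong degeneration of $\nabla^2f(z)$ only in the direction of $z$. Denoting by $\xi_z^\perp$ the component of $\xi$ orthogonal to $z$, we call $f$ \emph{tangentially elliptic} if
\begin{equation}\label{eq:tang}
\langle\nabla^2f(z)\xi,\xi\rangle\ge\lambda\frac{|\xi_z^\perp|^2}{|z|}\qquad\text{for all }|z|\ge1\text{ and all }\xi .
\end{equation}
This condition involves no symmetry, and it does not imply strict convexity. We say that $f$ is of \emph{mean curvature type} if it is tangentially elliptic and $3$-elliptic. Equivalently, $\nabla^2f$ dominates a positive multiple of the Hessian of the area integrand $\sqrt{1+|z|^2}$. For $N=1$, conditions of this kind go back to \textsc{Ladyzhenskaya \& Ural'tseva} \cite{LU}. Examples are $\sqrt{1+\langle\mathbb Cz,z\rangle}$ with any positive definite $\mathbb C$, in particular
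\begin{equation}\label{eq:cosserat}
f(z)=\sqrt{1+|z^{\sym}|^2+\tau|z^{\mathrm{skew}}|^2},\qquad z\in\R^{n\times n},\quad\tau>0 .
\end{equation}

For $\mu$-elliptic integrands without structure, the state of the art is as follows. By \textsc{Beck, Gmeineder \& Sch\"affner} \cite[Thm.~1.1]{BGS}, every minimizer satisfies
\begin{equation}\label{eq:BGS}
\nabla u\in\Le_{\loc}^{\frac{(2-\mu)n}{n-2}}\ \text{ if }n\ge3,\ \mu<1+\tfrac2n,\qquad
\nabla u\in\bigcap_{q<\infty}\Le^q_{\loc}\ \text{ if }n=2,\ \mu\le2 .
\end{equation}
\textsc{Fu\ss angel, Gmeineder \& Nguyen} \cite{FGN} proved that all minimizers belong to $\W^{1,1}$ if $\mu\le3$. For $\mu=3$ they also showed that $\mathcal H^{n-1}(\Sigma_u)=0$, and that $\nabla u\in\Le\log^2\Le_{\loc}$ if $u$ is locally bounded. For $\mu>3$ minimizers may jump, see \textsc{Gmeineder} \cite{Gme}. That $3$-ellipticity does not imply boundedness is described in \cite{FGN} as folklore; we are not aware of a published example.

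For uniformly elliptic problems of $p$-growth with $p\ge2$, \textsc{Campanato} \cite{Cam} proved H\"older continuity if $n\le p+2$. For $p=2$ this is sharp by the examples of \textsc{\v Sver\'ak \& Yan} \cite{SY}. The positive result comes from applying Sobolev's inequality to $|\nabla u|^{p/2}$. For $p=1$ this function is not controlled, because of the radial degeneration.

\section{Main results and strategy of proof}

Our first result shows that the threshold $n\le p+2$ nevertheless persists at $p=1$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f\in\C^2(\R^{N\times n})$ satisfy \eqref{eq:growth} and \eqref{eq:tang}, and let $u$ be a local $\BV$-minimizer. For $\B_{2r}(x_0)\Subset\Omega$ put $\mathcal E:=r+r^{1-n}|\D u|(\B_{2r}(x_0))$.
\begin{enumerate}
\item If $n\le3$, then $u$ is locally bounded, and
\[
\|u-(u)_{\B_r(x_0)}\|_{\Le^\infty(\B_r(x_0))}+\sup_{x\in\B_r(x_0),\ 0<\rho\le r/4}\frac{|\D u|(\B_\rho(x))}{\rho^{n-1}}\le c\,\mathcal E .
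\]
\item If $n\ge4$ and $1\le q<\frac n{n-3}$, then
\[
\Big(\fint_{\B_r(x_0)}|u-(u)_{\B_r(x_0)}|^q\dif x\Big)^{1/q}\le c\,\mathcal E .
\]
\end{enumerate}
The constant $c$ depends only on $n,N,\gamma,\Gamma,\lambda,\Lambda$ and, in {\rm(b)}, on $q$.
\end{theorem}

\begin{theorem}[Continuity and the singular set]\label{thm:mc}
Let $f\in\C^2(\R^{N\times n})$ be of mean curvature type, and let $u$ be a local $\BV$-minimizer.
\begin{enumerate}
\item If $n\le3$, then $u$ is continuous in $\Omega$.
\item For all $n\ge2$, the singular set satisfies $\dim_{\mathcal H}\Sigma_u\le n-2$.
\end{enumerate}
\end{theorem}

For this class of integrands and $n\le3$, the $\Le\log^2\Le$-regularity from \cite{FGN} thus becomes unconditional. Part (b) lowers the available dimension bound from $n-1$ to the value $n-2$ familiar from uniformly convex problems. The following examples, in which we have not optimized $N$, complement these results.

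\begin{theorem}[Singular minimizers]\label{thm:ex}
Let $n\ge2$, $N=\binom{n+2}3$ and $0<\alpha<n$.
\begin{enumerate}
\item Let $\mu>1$ satisfy $(2-\mu)\alpha<n-2$. Then there are a $\mu$-elliptic $f\in\C^\infty(\R^{N\times n})$ and a local $\BV$-minimizer $u\in\W^{1,1}(\B_1;\R^N)$, smooth away from the origin, such that $|u|$ and $|\nabla u|$ are positive multiples of $|x|^{1-\alpha}$ and $|x|^{-\alpha}$, respectively.
\item If $\alpha<n-2$, such a minimizer exists for a smooth integrand with \eqref{eq:growth} whose Hessian is comparable, from above and below, to that of $\sqrt{1+|z|^2}$.
\end{enumerate}
\end{theorem}

By (b), boundedness fails in every dimension $n\ge4$, and Theorem~\ref{thm:main}(b) fails for every $q>\frac n{n-3}$. For $n=3$ there is no H\"older exponent valid for all integrands of mean curvature type. Part (a) and \eqref{eq:BGS} immediately give:

\begin{corollary}
Let $n\ge2$ and $\mu>1$. Local $\BV$-minimizers are locally bounded for all $N$ and all $\mu$-elliptic integrands if and only if $n=2$ and $\mu\le2$. Moreover, the exponent $\frac{(2-\mu)n}{n-2}$ in \eqref{eq:BGS} cannot be increased. For pairs $(n,\mu)$ not covered by \eqref{eq:BGS}, there is no $q=q(n,\mu)>1$ such that all minimizers belong to $\W^{1,q}_{\loc}$.
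\end{corollary}

The construction carries over to symmetric gradients.

\begin{theorem}[Unbounded $\BD$-minimizers]\label{thm:BD}
Let $n\ge4$, $\mu>2$ and $q>1$. There are a $\mu$-elliptic $f\in\C^\infty(\R^{n\times n}_{\sym})$ and a local $\BD$-minimizer $u\in\W^{1,1}(\B_1;\R^n)$ with $u\notin\Le^\infty_{\loc}$ and $\varepsilon(u)\notin\Le^q_{\loc}$. If $n\ge10$, minimizers with $u\notin\Le^\infty_{\loc}$ exist for every $\mu>1$. If $n\ge20$, they exist for an integrand of mean curvature type.
\end{theorem}

Hence the standing hypothesis of \cite{BEG} is a genuine restriction. It cannot be dropped from the $\W^{1,4-\mu}_{\loc}$-regularity proved there for $2<\mu<3$. We do not decide whether $\BD$-minimizers are bounded for $n=3$; our estimates for \eqref{eq:cosserat} degenerate as $\tau\searrow0$.

We now describe the main points of the proofs.

\textbf{(a) Curvature of level sets.} Write $\nabla u=wE$ with $|E|=1$. Under \eqref{eq:tang}, the second order Caccioppoli inequality controls $w|\nabla E|^2$, but not $\nabla w$. Since $\nabla u$ is curl-free, this is enough to control the mean curvature of the level sets of each scalar function $\theta\cdot u$. We apply to them a version of \textsc{Simon}'s monotonicity formula \cite{Sim}. The use of level set curvature to prove boundedness is inspired by the work of \textsc{Cabr\'e} \cite{Cab} and \textsc{Cabr\'e \& Sanch\'on} \cite{CS} on stable solutions of scalar equations.

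\textbf{(b) Averaging and the critical dimension.} For systems, the curvature bound carries the unbounded factor $|E^\top\theta|^{-1}$. Averaging over $\theta$ removes it from $\Le^p$-integrals of the curvature exactly if $p<2$, and leads to the potential estimate of Proposition~\ref{prop:pot}. For $n=3$, however, the scale invariant exponent is $p=2$. We close this gap with a logarithmic cut-off: the energy in a ball of radius $2^{-k}$ is at most $c/k$ times the largest density ratio on the intermediate scales. This decay suffices to absorb the potential for every $p>1$.

\textbf{(c) The singular set.} The same monotonicity formula, now applied to the graphs of the components of $u$, shows that the averages of $|\nabla u|$ stay bounded outside a set of dimension $n-2$.

\textbf{(d) Singular minimizers.} We use equivariant homogeneous maps as in \cite{SY}, and the convex extension method of \textsc{Mooney \& Savin} \cite{MS}. For Theorem~\ref{thm:ex}(a), the gradients are confined to a convex cone on which $f^\infty$ is linear. Two spherical harmonics then enter the stress with opposite signs.

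\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects background material. Theorems~\ref{thm:main} and~\ref{thm:mc} are proved in Section~\ref{sec:reg}, and Theorems~\ref{thm:ex} and~\ref{thm:BD} in Section~\ref{sec:ex}. The appendix contains an extension lemma and a computation with spherical harmonics.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Matrices carry the Hilbert--Schmidt product, $\B_\rho:=\B_\rho(0)$, and $(u)_A$ is the mean value over $A$. We omit $\mathrm dx$ when no confusion can arise. We write $|x|_r:=\max\{|x|,r\}$ and, for $K\ge2$,
\[
\Theta_K(t):=\min\Big\{1,\frac{\log_+(t/K)}{\log K}\Big\}.
\]
Thus $\Theta_K=0$ on $[0,K]$, $\Theta_K=1$ on $[K^2,\infty)$ and $0\le t\Theta_K'(t)\le1/\log K$. The letter $c$ denotes constants depending only on the data, and $o(1)$ refers to $j\to\infty$.

\subsection{Semicontinuity and partial regularity}
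For open $U$, the functional $u\mapsto f(\D u)(U)$ is lower semicontinuous under $\Le^1$-convergence. If $\tilde u_j$ are mollifications of $u$ and $\partial U$ is null for $\mathcal L^n+|\D u|$, then $\int_Uf(\nabla\tilde u_j)\to f(\D u)(U)$. See \cite{AFP} for these facts. We also need the following criterion.

\begin{theorem}[Anzellotti \& Giaquinta \cite{AG}]\label{thm:AG}
Let $f$ satisfy \eqref{eq:growth}, and let $u$ be a local $\BV$-minimizer. If $\nabla^2f(z_0)$ is positive definite and $\rho^{-n}|\D u-z_0\mathcal L^n|(\B_\rho(x))\to0$ as $\rho\searrow0$, then $x\notin\Sigma_u$.
\end{theorem}

\subsection{Miscellaneous bounds}
Convexity and \eqref{eq:growth} imply
\begin{equation}\label{eq:coerc}
|\nabla f(z)|\le\Gamma,\qquad\langle\nabla f(z),z\rangle\ge\gamma|z|-\Gamma .
\end{equation}
The Sobolev--Poincar\'e inequality holds with medians in place of mean values. Suppose that $v\in\W^{1,1}(\B_\rho)$, that $a<b$, and that both $\{v\le a\}$ and $\{v\ge b\}$ have measure at least $2^{-n-1}\mathcal L^n(\B_\rho)$. Poincar\'e's inequality for the truncation of $v$ then gives
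\begin{equation}\label{eq:iso}
b-a\le c\rho^{1-n}\int_{\B_\rho\cap\{a<v<b\}}|\nabla v| .
\end{equation}
Finally, a matrix $E\in\R^{N\times n}$ with $|E|=1$ has a column of length at least $n^{-1/2}$. Hence, for $1\le p<2$,
\begin{equation}\label{eq:avg}
\fint_{\Sp^{N-1}}|E^\top\theta|\dif\theta\ge\frac1c,\qquad\fint_{\Sp^{N-1}}|E^\top\theta|^{1-p}\dif\theta\le c(n,N,p).
\end{equation}

\section{Regularity and the proofs of Theorems \ref{thm:main} and \ref{thm:mc}}\label{sec:reg}

Let $f$ satisfy \eqref{eq:growth}, let $u$ be a local $\BV$-minimizer, and let $\B_{2r}(x_0)\Subset\Omega$. We fix a ball $B$ centred at $x_0$, with radius in $(\frac32r,2r)$, such that $|\D u|(\partial B)=0$.

\subsection{The viscosity approximation}
Minimizers need not be unique, so the approximation has to select the given map $u$. We use a penalized form of the Ekeland-type construction from \cite{BS}.

\begin{proposition}\label{prop:approx}
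There are maps $u_j\in\W^{1,2}(B;\R^N)\cap\W^{2,2}_{\loc}(B;\R^N)$ and positive numbers $\delta_j,\epsilon_j,\tau_j\to0$ with the following properties, where
\[
w_j:=|\nabla u_j|,\qquad\sigma_j:=\nabla f(\nabla u_j),\qquad q_j:=\sum_{k=1}^n\langle\nabla^2f(\nabla u_j)\partial_k\nabla u_j,\partial_k\nabla u_j\rangle .
\]
First, $u_j\to u$ in $\Le^1(B)$, $\delta_j\|u_j\|_{\W^{1,2}(B)}^2\to0$ and $\limsup_j\int_B(1+w_j)\le cr^{n-1}\mathcal E$. Secondly,
\begin{align}
\Big|\int_B\langle\sigma_j+\delta_j\nabla u_j,\nabla\varphi\rangle\Big|&\le\epsilon_j\|\varphi\|_{\Le^1}&&\text{for }\varphi\in\W_0^{1,2}(B;\R^N),\label{eq:EL}\\
\int_B\phi^2q_j&\le c\int_B|\nabla\phi|^2w_j+\tau_j\|\phi\|_{\W^{1,\infty}}^2&&\text{for }\phi\in\W_c^{1,\infty}(B).\label{eq:Cacc}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. Convergence of the infima.} Let $\tilde u_j$ be mollifications of $u$, and put $\mathcal D_j:=\tilde u_j+\W_0^{1,2}(B;\R^N)$ and $i_j:=\inf_{\mathcal D_j}F[-;B]$. Choose a ball $B'$ with $B\Subset B'\Subset\Omega$ and $|\D u|(\partial B')=0$. Extend almost minimizers in $\mathcal D_j$ by $\tilde u_j$ to $B'$. Along a subsequence realizing $\liminf i_j$, they converge in $\Le^1$ to some $v\in\BV(B';\R^N)$ with $v=u$ outside $B$. Minimality and lower semicontinuity give
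\[
f(\D u)(B')\le f(\D v)(B')\le\liminf_j i_j+f(\D u)(B'\setminus B).
\]
Since $i_j\le F[\tilde u_j;B]\to f(\D u)(B)$, we conclude that $i_j\to f(\D u)(B)$.

\emph{Step 2. Definition of $u_j$.} Choose $\delta_j\searrow0$ with $\delta_j\|\tilde u_j\|^2_{\W^{1,2}(B)}\to0$, and put $f_j:=f+\frac{\delta_j}2|\cdot|^2$. Then $d_j:=\int_Bf_j(\nabla\tilde u_j)-i_j\to0$. Let $\epsilon_j:=\sqrt{d_j}+1/j$ and
\[
\|v\|_*:=\sup\Big\{\int_Bv\cdot\psi\colon\ \psi\in\C^1_c(B;\R^N),\ |\psi|+|\nabla\psi|\le1\Big\}\le\|v\|_{\Le^1}.
\]
Let $u_j$ minimize the convex and coercive functional $\int_Bf_j(\nabla v)+\epsilon_j\|v-\tilde u_j\|_*$ over $\mathcal D_j$. Comparison with $\tilde u_j$ yields
\[
\big(F[u_j;B]-i_j\big)+\frac{\delta_j}2\int_Bw_j^2+\epsilon_j\|u_j-\tilde u_j\|_*\le d_j,
\]
where all three terms are non-negative. Together with Poincar\'e's inequality and compactness in $\BV$, this proves the first group of assertions.

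\emph{Step 3. The two inequalities.} Comparison with $u_j\pm t\varphi$ gives \eqref{eq:EL}, even with $\|\varphi\|_*$ on the right. We use difference quotients in direction $e_k$ and take $\varphi=\Delta_{-h}(\phi^2\Delta_hu_j)$, for which $\|\varphi\|_*\le\|\phi\|_\infty^2\int_Bw_j$. Since $\delta_j\le\nabla^2f_j\le\Lambda+\delta_j$, the usual argument shows that $u_j\in\W^{2,2}_{\loc}$. Letting $h\to0$ and using the Cauchy--Schwarz inequality for the form $\nabla^2f_j(\nabla u_j)$, we find
\[
\int_B\phi^2q_j\le4\int_B(\Lambda w_j+\delta_jw_j^2)|\nabla\phi|^2+2n\epsilon_j\|\phi\|_\infty^2\int_Bw_j .
\]
This is \eqref{eq:Cacc}.
\end{proof}

\subsection{Uniform integrability}
The next lemma is needed only for Theorem~\ref{thm:mc}. In qualitative form it is due to \cite{FGN}; we require a scale invariant version. The second test function below is a variant of the one in \cite{Bil}.

\begin{lemma}\label{lem:UI}
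Let $f$ be $3$-elliptic. For every $W<\infty$ there is a function $\omega_W$ with $\omega_W(L)\to0$ as $L\to\infty$ such that, for all $\B_\rho(x)\subset B$,
\[
\limsup_j\fint_{\B_\rho(x)}w_j\le W\quad\Longrightarrow\quad\limsup_j\fint_{\B_{\rho/2}(x)}w_j\one_{\{w_j>L\}}\le\omega_W(L).
\]
\end{lemma}

\begin{proof}
By scaling and subtracting constants we may assume that $\B_\rho(x)=\B_1$ and $(u_j)_{\B_1}=0$. Then $\limsup_j\|u_j\|_{\Le^{n/(n-1)}(\B_1)}\le cW$. Let $\eta\in\C_c^\infty(\B_1;[0,1])$ equal $1$ on $\B_{1/2}$, and let $K,L\ge2$. In both tests below, the terms containing $\delta_j$ or $\epsilon_j$ are $o(1)$.

Testing \eqref{eq:EL} with $\eta\,\Theta_K(|u_j|)u_j$ and using \eqref{eq:coerc}, we obtain
\[
\int_{\{|u_j|\ge K^2\}}\eta w_j\le\frac c{\log K}\int_{\B_1}w_j+c\int_{\B_1\cap\{|u_j|>K\}}|u_j|+o(1)\le\frac{c(W)}{\log K}+o(1).
\]
Next, \eqref{eq:mu} with $\mu=3$ and \eqref{eq:Cacc} give
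\[
\int\eta|\nabla\Theta_L(w_j)|\le\frac c{\log L}\Big(\int_{\B_1}w_j\Big)^{1/2}\Big(\int\eta^2q_j\Big)^{1/2}\le\frac{c(W)}{\log L}+o(1).
\]
Let $\Pi$ be the nearest point projection onto the closed ball of radius $K^2$ in $\R^N$. We test with $\eta\,\Theta_L(w_j)\Pi(u_j)$, noting that $w_j\le L^2$ wherever $\nabla\Theta_L(w_j)\ne0$. This yields
\[
\int_{\{|u_j|<K^2\}}\eta\,\Theta_L(w_j)w_j\le c\int_{\{|u_j|\ge K^2\}}\eta w_j+cK^2\Big(\frac1L\int_{\B_1}w_j+\int\eta|\nabla\Theta_L(w_j)|\Big)+o(1).
\]
Altogether, $\limsup_j\int_{\{w_j>L^2\}}\eta w_j\le c(W)(1/\log K+K^2/\log L)$. For large $L$, choose $K=(\log L)^{1/4}$.
\end{proof}

\subsection{A monotonicity formula and a potential estimate}
This subsection does not use minimality. Given $U\in\W^{2,2}(\B_R;\R^N)$, put $w:=|\nabla U|$, $E:=\nabla U/w$ and $\kappa:=\one_{\{w>1\}}|\nabla E|$. Since $w\,\partial_kE=(\partial_k\nabla U)^\perp_{\nabla U}$, condition \eqref{eq:tang} gives for $U=u_j$
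\begin{equation}\label{eq:kappa}
\lambda w_j\kappa_j^2\le q_j .
\end{equation}
For $\theta\in\R^N$ with $|\theta|\le2$, we further define
\[
v:=\theta\cdot U,\qquad\varrho:=|E^\top\theta|=\frac{|\nabla v|}w,\qquad\nu:=\frac{\nabla v}{|\nabla v|},\qquad T:=|\nabla v|(\mathrm{Id}-\nu\otimes\nu).
\]
On $\{\nabla v=0\}$ we set $T=0$ and read $\varrho^{1-p}$ as $0$.

\begin{lemma}[Monotonicity formula]\label{lem:mono}
We have $|T\nabla w|\le cw^2\kappa$ a.e.\ on $\{w>1\}$. Let $\zeta\in\W^{1,2}(\B_R)$ be bounded, non-negative and zero on $\{w\le1\}$. Then, for $1\le p<2$, $0<\rho\le R$, every open interval $I$ and $A:=\B_R\cap\{v\in I\}$,
\begin{equation}\label{eq:mono}
\frac1{\rho^{n-1}}\int_{A\cap\B_\rho}\zeta|\nabla v|\le\frac c{R^{n-1}}\int_A\zeta|\nabla v|+c\int_A\frac{\zeta w\varrho^{1-p}\kappa^p|x|^p+|T\nabla\zeta||x|}{|x|_\rho^{n-1}} .
\end{equation}
\end{lemma}

\begin{proof}
The field $T$ is a Lipschitz function of $\nabla v$. Hence $T\in\W^{1,2}$, and $\nabla T=0$ a.e.\ on $\{\nabla v=0\}$. Elsewhere, with $P:=\mathrm{Id}-\nu\otimes\nu$, the chain rule gives
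\[
\Div T=-h\nu,\qquad h:=\tr(P\nabla^2v).
\]
Let $a:=E^\top\theta$, so that $\nabla v=wa$, $Pa=0$ and $\nabla^2v=a\otimes\nabla w+w\nabla a$. On $\{w>1\}$ we thus have $|h|=w|\tr(P\nabla a)|\le cw\kappa$. The symmetry of $\nabla^2v$ implies
\[
|a|P\nabla w=wP(\nabla a-\nabla a^\top)\nu,
\]
and this proves the first assertion.

For \eqref{eq:mono} we may assume $\rho\le R/2$. Let $\chi\ge0$ be bounded and Lipschitz. Since $T\nabla v=0$, every compactly supported Lipschitz field $X$ satisfies
\[
\int\chi(v)\zeta\langle T,\nabla X\rangle=\int\chi(v)\big(\zeta h\,\nu\cdot X-T\nabla\zeta\cdot X\big).
\]
Take $X:=\eta|x|_\rho^{1-n}x$, where $\eta\in\C_c^\infty(\B_R;[0,1])$ equals $1$ on $\B_{R/2}$ and $|\nabla\eta|\le4/R$. With $s:=|\nu\cdot x|/|x|\le1$, we have
\[
\langle P,\nabla X\rangle=(n-1)\rho^{1-n}\ \text{ in }\B_\rho,\qquad
\langle P,\nabla X\rangle\ge(n-1)\eta s^2|x|^{1-n}-cR^{1-n}\ \text{ in }\B_R\setminus\B_\rho .
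\]
The conjugate exponent of $p$ exceeds $2$ and $s\le1$, so Young's inequality gives
\[
|h||x|s\le\tfrac12|\nabla v|s^2+|\nabla v|^{1-p}|h|^p|x|^p\le\tfrac12|\nabla v|s^2+cw\varrho^{1-p}\kappa^p|x|^p
\]
on $\{w>1,\ \nabla v\neq0\}$. The first term can be absorbed in both regions. Letting $\chi\nearrow\one_I$ completes the proof.
\end{proof}

\begin{proposition}[Potential estimate]\label{prop:pot}
Let $1<p<2$, $r_k:=2^{-k}R$ and $M_k:=r_k^{1-n}\int_{\B_{r_k}}(1+w)$. Then, for all $l\ge0$ and with $c=c(n,N,p)$,
\[
|(U)_{\B_{r_l}}-(U)_{\B_R}|+M_l\le cM_0+c\int_{\B_R}w\kappa^p\frac{|x|^p}{|x|_{r_l}^{n-1}}\dif x .
\]
\end{proposition}

\begin{proof}
Fix $\theta\in\Sp^{N-1}$, and let $\Xi_\theta$ be the measure on $\B_R$ with density
\[
R^{1-n}w+\big(1+w\varrho^{1-p}\kappa^p|x|^p\big)|x|_{r_l}^{1-n}.
\]
We apply Lemma~\ref{lem:mono} with $\zeta:=\min\{1,(w-1)_+\}$. Since $\varrho\le1$, on $\{\nabla v\ne0\}$ we have
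\[
|T\nabla\zeta||x|\le c\one_{\{1<w<2\}}\kappa|x|\le c(1+w\varrho^{1-p}\kappa^p|x|^p).
\]
As $(1-\zeta)|\nabla v|\le2$, it follows for $k\le l$ and all open intervals $I$ that
\begin{equation}\label{eq:slab}
r_k^{1-n}\int_{\B_{r_k}\cap\{v\in I\}}|\nabla v|\le cr_k+c\,\Xi_\theta(\{v\in I\}).
\end{equation}

Let $m_k$ be a median of $v$ on $\B_{r_k}$, and suppose for instance that $m_l\ge m_0$. The possibly empty intervals
\[
I_k:=\big(\max_{i\le k}m_i,\ \max_{i\le k+1}m_i\big),\qquad0\le k<l,
\]
are pairwise disjoint, lie between $m_k$ and $m_{k+1}$, and have total length at least $m_l-m_0$. By \eqref{eq:iso} on $\B_{r_k}$ and \eqref{eq:slab}, the length of $I_k$ is at most $cr_k+c\,\Xi_\theta(\{v\in I_k\})$. Summation gives $|m_l-m_0|\le cR+c\,\Xi_\theta(\B_R)$. By Poincar\'e's inequality and \eqref{eq:slab} with $I=\R$, medians may be replaced by mean values. Therefore
\[
\big|\theta\cdot\big((U)_{\B_{r_l}}-(U)_{\B_R}\big)\big|+r_l^{1-n}\int_{\B_{r_l}}|\nabla v|\le cR+c\,\Xi_\theta(\B_R).
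\]
We now average over $\theta$, using \eqref{eq:avg} and $\int_{\B_R}|x|^{1-n}\le cR\le cM_0$.
\end{proof}

\subsection{Boundedness and integrability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R:=r/4$ and $x\in\B_r(x_0)$. We use the notation of Proposition~\ref{prop:pot} for $U=u_j$, with balls centred at $x$. Note that $\limsup_jM_0\le c\mathcal E$ and $|(u)_{\B_R(x)}-(u)_{\B_r(x_0)}|\le c\mathcal E$.

\emph{Step 1. Logarithmic decay of the energy for $n=3$.} Fix $L\in\mathbb N$ and put $\overline M:=\max_{k\le L}M_k\ge R$. For $1\le k\le L$, we apply \eqref{eq:Cacc} with $\phi(y):=\min\{1,\log_+(R/|y-x|)/(k\log2)\}$. By \eqref{eq:kappa}, for all sufficiently large $j$ and all these $k$,
\begin{equation}\label{eq:logdecay}
\int_{\B_{r_k}(x)}w_j\kappa_j^2\le\frac c{k^2}\sum_{i<k}M_i+o(1)\le\frac{c\overline M}k .
\end{equation}

\emph{Step 2. Absorbing the potential.} Let $1\le K\le l\le L$. Put $A_k:=\B_{r_k}(x)\setminus\B_{r_{k+1}}(x)$ for $k<l$, $A_l:=\B_{r_l}(x)$, and $a_k:=\int_{A_k}w_j\kappa_j^2$; for $k>l$ let $a_k:=0$. H\"older's inequality gives
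\[
\mathcal P_{K,l}:=\int_{\B_{r_K}(x)}w_j\kappa_j^{3/2}\frac{|y-x|^{3/2}}{|y-x|_{r_l}^2}\dif y\le c\sum_{k=K}^lM_k^{1/4}a_k^{3/4}.
\]
By \eqref{eq:logdecay} and H\"older's inequality for sums,
\[
\sum_{k=m}^{2m-1}a_k^{3/4}\le m^{1/4}\Big(\sum_{k\ge m}a_k\Big)^{3/4}\le c\overline M^{3/4}m^{-1/2}.
\]
Summing over $m=2^iK$, $i\ge0$, we obtain $\mathcal P_{K,l}\le c\overline MK^{-1/2}$. Proposition~\ref{prop:pot} on $\B_{r_K}(x)$ with $p=\frac32$ thus yields
\begin{equation}\label{eq:key}
|(u_j)_{\B_{r_l}(x)}-(u_j)_{\B_{r_K}(x)}|+M_l\le c_1M_K+c_1\overline MK^{-1/2},
\end{equation}
where $c_1\geq1$ depends only on the data. Fix $K_0\ge4c_1^2$ and let $L\ge K_0$. Since $M_k\le4^kM_0$, inequality \eqref{eq:key} gives $\overline M\le c_14^{K_0}M_0+\frac12\overline M$. Hence
\begin{equation}\label{eq:dens}
\overline M\le cM_0 .
\end{equation}
We insert this into \eqref{eq:key} with $K=1$, use Poincar\'e's inequality on $\B_R(x)$, and let $j\to\infty$. It follows that
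\[
|(u)_{\B_{r_L}(x)}-(u)_{\B_R(x)}|+r_L^{-2}|\D u|(\B_{r_L}(x))\le c\mathcal E\qquad\text{for all }L .
\]
Letting $L\to\infty$ at Lebesgue points proves (a) for $n=3$.

If $n=2$, we regard $u_j$ as a function of three variables. By Fubini's theorem, \eqref{eq:Cacc} holds for the cut-off functions of Step~1, and so the same argument applies.

\emph{Step 3. The case $n\ge4$.} Choose $p\in(1,2)$ with $q<n/(n-1-p)$. Letting $l\to\infty$ in Proposition~\ref{prop:pot}, we have for a.e.\ $x\in\B_r(x_0)$
\[
|u_j(x)-(u_j)_{\B_R(x)}|\le cr^{1-n}\int_B(1+w_j)+c\int_{\B_R(x)}\frac{w_j\kappa_j^p}{|x-y|^{n-1-p}}\dif y .
\]
By H\"older's inequality, \eqref{eq:Cacc} and \eqref{eq:kappa}, $\limsup_j\int_{\B_{5r/4}(x_0)}w_j\kappa_j^p\le cr^{n-1-p}\mathcal E$. The kernel has $\Le^q(\B_R)$-norm $cr^{n/q+p+1-n}$. Young's convolution inequality and Fatou's lemma now give (b).
\end{proof}

\subsection{Continuity}

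\begin{proof}[Proof of Theorem \ref{thm:mc}{\rm(a)}]
We keep the notation of the previous proof for $n=3$; the case $n=2$ is reduced to it as before, with Lemma~\ref{lem:UI} applied in the plane. Let $L\geq\max\{K_0,4\}$, $1\le K\le L$, $l=L$ and $H:=2^{L/4}$. We apply Lemma~\ref{lem:mono} on $\B_{r_K}(x)$ with $\zeta=\Theta_H(w_j)$, $I=\R$ and $p=\frac32$. Here $|T\nabla\zeta|\le cw_j\kappa_j/L$. Averaging over $\theta$ gives
\[
r_L^{-2}\int_{\B_{r_L}(x)}\zeta w_j\le cr_K^{-2}\int_{\B_{r_K}(x)}w_j\one_{\{w_j>H\}}+c\mathcal P_{K,L}+\frac cL\sum_{k=K}^LM_k^{1/2}a_k^{1/2}.
\]
By \eqref{eq:logdecay}, \eqref{eq:dens} and the Cauchy--Schwarz inequality, the last two terms are at most $cM_0(K^{-1/2}+L^{-1/2})$. Moreover, $1+(1-\zeta)w_j\le2H^2$. Let $\mathcal M_L(x):=\limsup_jM_L$. Lemma~\ref{lem:UI} on $\B_R(x)$, with $W=c\mathcal E/r$, yields
\[
\mathcal M_L(x)\le cr_K^{-2}R^3\omega_W(2^{L/4})+c\mathcal EK^{-1/2}+cR\,2^{-L/2}.
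\]
Letting first $L\to\infty$ and then $K\to\infty$, we see that $\mathcal M_L\to0$ uniformly on $\B_r(x_0)$. By \eqref{eq:key} and \eqref{eq:dens},
\[
|(u)_{\B_{r_L}(x)}-(u)_{\B_{r_K}(x)}|\le c\mathcal M_K(x)+c\mathcal EK^{-1/2}.
\]
Thus the continuous functions $x\mapsto(u)_{\B_{r_L}(x)}$ converge uniformly, and their limit represents $u$.
\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{thm:mc}{\rm(b)}]
By \eqref{eq:Cacc} and $|\nabla\sigma_j|^2\le\Lambda q_j$, we may pass to a subsequence such that $q_j\mathcal L^n\stackrel*\rightharpoonup\mathfrak q$ locally in $B$ and $\sigma_j\to\sigma$ in $\Le^2_{\loc}(B)$. Here $\sigma\in\W^{1,2}_{\loc}$ and $|\nabla\sigma|^2\mathcal L^n\le\Lambda\mathfrak q$. Fix $\epsilon\in(0,1)$. By the density theorem for Radon measures, $\mathcal H^{n-2+\epsilon}$-a.e.\ $x\in B$ satisfies
\begin{equation}\label{eq:good}
\mathfrak q(\overline{\B}_\rho(x))\le C\rho^{n-2+\epsilon}\qquad\text{for all small }\rho>0,
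\end{equation}
with $C=C(x)$. It suffices to show that such a point is regular. We assume $x=0$ and write $\hat w_j:=(1+w_j^2)^{1/2}$.

\emph{Step 1. Steep parts of the graphs have small density.} We claim that for every $\delta>0$ there are $R>0$ and $L\ge2$ with the following property. If $\rho=2^{-l-2}R$ with $l\ge0$ and $j$ is large, depending on $\rho$, then
\begin{equation}\label{eq:graph}
\int_{\B_\rho\cap\{|u_j^i-t|<\rho\}}\frac{|\nabla u_j^i|^3}{\hat w_j^2}\one_{\{\hat w_j>L^2\}}\le\delta^3\rho^n\qquad\text{for all }t\in\R,\ 1\le i\le N .
\end{equation}

We apply Lemma~\ref{lem:mono} in dimension $n+1$ to $U(y,s):=(u_j(y),s)$ and $\theta:=(e_i,-1)$, so that $v=u_j^i(y)-s$ and $w=\hat w_j$. The quantity $w\kappa^2$ is at most the Hessian of the area integrand at $\nabla u_j$, evaluated on the $\partial_k\nabla u_j$ and summed over $k$. Hence $w\kappa^2\le cq_j$. Take $p=1$, $I=(-\rho,\rho)$ and $\zeta=g^2$, where $g:=\varrho\,\Theta_L(w)$. Since $|\nabla v|=\varrho w$, the bounds $|\nabla\varrho|\le c\kappa$ and $|T\nabla w|\le cw^2\kappa$ on $\{w>1\}$ give
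\[
\zeta w\kappa+|T\nabla\zeta|\le cg|\nabla v|\kappa .
\]
Let $\mathbf B_k\subset\R^{n+1}$ be the ball of radius $r_k=2^{-k}R$ centred at $(0,t)$, and put
\[
G_k:=\frac1{\rho\,r_k^n}\int_{\mathbf B_k\cap\{|v|<\rho\}}g^2|\nabla v|\dif y\dif s .
\]
Each vertical line meets $\{|v|<\rho\}$ in an interval of length $2\rho$. Therefore \eqref{eq:mono}, the Cauchy--Schwarz inequality on dyadic annuli and \eqref{eq:good} imply, for $k\le l$ and large $j$,
\[
G_k\le cG_0+c\sum_{k'\le k}G_{k'}^{1/2}\Big(r_{k'}^{2-n}\int_{\B_{r_{k'}}}q_j\Big)^{1/2}\le cG_0+C'R^{\epsilon/2}\max_{k'\le l}G_{k'}^{1/2}.
\]
Here $C'$ depends only on $C$, $\epsilon$ and the data. Consequently
\[
G_l\le cG_0+C'^2R^\epsilon\le cR^{-n}\int_{\B_R}\hat w_j\one_{\{\hat w_j>L\}}+C'^2R^\epsilon .
\]
Since $r_l=4\rho$, the left-hand side of \eqref{eq:graph} is at most $c\rho^nG_l$. Choosing first $R$ small and then, by Lemma~\ref{lem:UI}, $L$ large, we obtain the claim.

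\emph{Step 2. The averages of $w_j$ are bounded.} Let $\delta\in(0,1)$, and let $R,L,\rho,j$ be as in Step~1. Put $W_j:=\fint_{\B_\rho}\hat w_j$. Let $b_j^i$ be a median of $u_j^i$ on $\B_\rho$, and $V:=u^i_j-b_j^i$. We have pointwise
\[
|\nabla V|\le L^2+\delta\hat w_j+\delta^{-2}\frac{|\nabla V|^3}{\hat w_j^2}\one_{\{\hat w_j>L^2\}} .
\]
Let $H:=\delta^{-1/2}(L^2+\delta W_j)\geq1$. The set $\{|V|<H\rho\}$ is covered by $cH$ of the slabs in \eqref{eq:graph}, whence
\[
\fint_{\B_\rho}|\nabla V|\one_{\{|V|<H\rho\}}\le L^2+\delta W_j+c\delta H\le c\delta^{1/2}H .
\]
Poincar\'e's inequality for the truncation of $V$ at height $H\rho$ shows that $\{|V|\ge H\rho\}$ occupies at most the fraction $c\delta^{1/2}$ of $\B_\rho$. By the H\"older and Sobolev--Poincar\'e inequalities,
\[
\frac1\rho\fint_{\B_\rho}|V|\le H+c\delta^{1/(2n)}W_j\le\delta^{-1/2}L^2+c\delta^{1/(2n)}W_j .
\]
On the other hand, we may test \eqref{eq:EL} with $\eta(u_j-b_j)$ for a cut-off function $\eta$. By \eqref{eq:coerc}, this gives
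\[
\fint_{\B_{\rho/2}}\hat w_j\le c+\frac c\rho\fint_{\B_\rho}|u_j-b_j|+o(1).
\]
Fix $\delta$ small in terms of the data. Then $W(\rho):=\limsup_j\fint_{\B_\rho}\hat w_j$ satisfies $W(\rho/2)\le c\delta^{-1/2}L^2+\frac12W(\rho)$ for all $\rho=2^{-l-2}R$. Thus $W(\rho)$ is bounded as $\rho\searrow0$, and Lemma~\ref{lem:UI} yields
\begin{equation}\label{eq:tight}
\lim_{K\to\infty}\limsup_{\rho\searrow0}\limsup_j\fint_{\B_\rho}w_j\one_{\{w_j>K\}}=0 .
\end{equation}

\emph{Step 3. Conclusion.} By \eqref{eq:good} and Poincar\'e's inequality, there is $\sigma_0$ with $\fint_{\B_\rho}|\sigma-\sigma_0|\to0$. By \eqref{eq:tight}, for some $K$, all small $\rho$ and all large $j$, we have $w_j\le K$ on at least half of $\B_\rho$. So $\sigma_0$ lies in the compact set $\nabla f(\{|z|\le K\})$, say $\sigma_0=\nabla f(z_0)$. For every $K$, \eqref{eq:mu} gives $|\nabla u_j-z_0|\le c(K,z_0)|\sigma_j-\sigma_0|$ on $\{w_j\le K\}$. Combining this with \eqref{eq:tight} and lower semicontinuity, we obtain $\rho^{-n}|\D u-z_0\mathcal L^n|(\B_\rho)\to0$. By Theorem~\ref{thm:AG}, the origin is a regular point.
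\end{proof}

\section{Singular minimizers and the proofs of Theorems \ref{thm:ex} and \ref{thm:BD}}\label{sec:ex}

\subsection{Equivariant gradients and stresses}
For $\omega,\omega'\in\Sp^{n-1}$ write $t:=\omega\cdot\omega'$ and $s:=1-t^2$. For $d\in\{1,3\}$, let $Y_d$ be the vector of an orthonormal basis of the spherical harmonics of degree $d$, multiplied by a constant so that $|Y_d|=1$. We take $Y_1(\omega)=\omega$, and $Y_3$ has $\binom{n+2}3-n$ components. By the addition theorem, $Y_d(\omega)\cdot Y_d(\omega')=P_d(t)$, where
\[
P_1(t)=t,\qquad P_3(t)=\frac{(n+2)t^3-3t}{n-1}.
\]
For $0<\alpha<n$ and $m\ge0$, we define the even maps
\[
Z_d:=(1-\alpha)Y_d\otimes\omega+\nabla_{\Sp}Y_d,\qquad S_d^m:=Y_d\otimes\omega+\frac{m+n-1}{d(d+n-2)}\nabla_{\Sp}Y_d .
\]
Since $\Delta_{\Sp}Y_d=-d(d+n-2)Y_d$, we have for $x\ne0$ and $\omega=x/|x|$
\begin{equation}\label{eq:div}
\nabla(|x|^{1-\alpha}Y_d)=|x|^{-\alpha}Z_d,\qquad\Div(|x|^mS_d^m)=0 .
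\end{equation}
The norms $|Z_d|$ are constant. The matrices $Z_1=\mathrm{Id}-\alpha\,\omega\otimes\omega$ and $S_1^m$ are symmetric. Moreover, $Z_3$ has mean value zero, because $\int\nabla_{\Sp}Y_3=(n-1)\int Y_3\otimes\omega=0$.

\begin{lemma}\label{lem:pair}
With $\beta:=m+n-\alpha$, we have
\begin{align*}
\langle S_1^m(\omega),Z_1(\omega')\rangle&=\beta-\frac{\alpha m}{n-1}s,\\
\langle S_3^m(\omega),Z_3(\omega')\rangle&=\beta-\frac{\alpha m+(n+2)(\beta-2)}{n-1}s-\frac{(n+2)(2+\alpha)(2-m)}{n^2-1}s^2 .
\end{align*}
\end{lemma}

The computation is given in Section~\ref{sec:pair}.

\subsection{Construction of the integrands}

\begin{proposition}\label{prop:int}
Let $V$ be a finite dimensional inner product space, and let $Z,S\colon\Sp^{n-1}\to V$ be smooth and even. Suppose that $\langle S(\omega),Z(\omega')\rangle=C(s)$, where $C(s)\le C(0)-c_0s$ on $[0,1]$ for some $c_0>0$.
\begin{enumerate}
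\item Let $C(0)=-1$, let $\ell$ be a linear functional on $V$ with $\ell\circ Z=1$, and let $\mu>1$. Then there is a smooth $\mu$-elliptic $f$ on $V$ such that $\nabla f(aZ)=\nabla\ell+a^{1-\mu}S$ for all large $a$.
\item Let $C(0)=1$, and let $Z$ have constant norm and mean value zero. Let $\tilde S$ be smooth and even, with $\langle\tilde S(\omega),Z(\omega')\rangle=\tilde C(s)$ for a polynomial $\tilde C$ with $\tilde C(0)=1$. Then there is a smooth $f$ with \eqref{eq:growth}, whose Hessian is comparable to that of $\sqrt{1+|z|^2}$, such that $\nabla f(aZ)=S-a^{-2}\tilde S$ for all large $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. A convex function vanishing on the image of $Z$.} We have
\[
\langle S(\omega)-S(\omega'),Z(\omega)-Z(\omega')\rangle=2(C(0)-C(s))\ge2c_0s,
\]
and $\sqrt s$ is comparable to the distance in projective space. Hence $|Z(\omega)-Z(\omega')|$ is comparable to $\sqrt s$, and $Z$ embeds projective space onto a compact submanifold $\mathcal Z\subset V$. Moreover,
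\[
\langle S(\omega),Z(\omega)-Z(\omega')\rangle\ge c^{-1}|Z(\omega)-Z(\omega')|^2 .
\]
Lemma~\ref{lem:ext} provides a smooth, uniformly convex $\Phi$ on $V$ with $\Phi(Z)=0$ and $\nabla\Phi(Z)=S$. The mean value $\bar Z$ of $Z$ satisfies $\Phi(\bar Z)<0$.

\emph{Step 2. Two homogeneous functions.} We construct positively $1$-homogeneous functions $f_0$ and $\varphi$, smooth and positive on $V\setminus\{0\}$, such that $f_0$ is convex, $\varphi(Z)=1$, and
\begin{equation}\label{eq:alt}
\text{at every $z\neq0$, one of }\nabla^2f_0(z),\ -\nabla^2\varphi(z)\text{ is positive definite on }z^\perp .
\end{equation}

In case (a), write $z=\ell(z)\bar Z+z^\circ$ with $z^\circ\in\ker\ell$. Let $\mathsf N$ be the Minkowski functional of the smooth, positively curved convex body $\{y\in\ker\ell\colon\Phi(\bar Z+y)\le\frac12\}$. Let $\psi_0$ be an even standard mollifier, positive exactly on $(-1,1)$, and put
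\[
f_0(z):=\int_{-1}^1\big|\ell(z)+\tau\mathsf N(z^\circ)\big|\psi_0(\tau)\dif\tau .
\]
As a function of $(\ell,\mathsf N)$, the right-hand side is convex, non-decreasing in $\mathsf N\geq0$, and smooth off the origin. It equals $|\ell|$ for $\mathsf N\le|\ell|$. For $\mathsf N>|\ell|$, its $\mathsf N$-derivative is positive and its Hessian has rank one. Hence $f_0$ is convex, smooth on $V\setminus\{0\}$, and equal to $|\ell|$ on $\mathcal K:=\{\mathsf N(z^\circ)\le|\ell(z)|\}$. Outside $\mathcal K$, the kernel of $\nabla^2f_0(z)$ is $\R z$.

On a conical neighbourhood of $\mathcal K\setminus\{0\}$, put
\[
\varphi(z):=|\ell(z)|\Big(1-\Phi\Big(\bar Z+\frac{z^\circ}{|\ell(z)|}\Big)\Big).
\]
On $\mathcal K\setminus\{0\}$ we have $\varphi\ge\frac12|\ell|>0$, and $-\nabla^2\varphi(z)$ is positive semidefinite with kernel $\R z$. We extend $\varphi$ by a partition of unity on the unit sphere. Then \eqref{eq:alt} holds. As $\mathcal Z$ lies in the interior of $\mathcal K$, we have $\nabla f_0(Z)=\nabla\ell$. Also $\nabla\varphi(Z)=-S$: both sides agree on $\ker\ell$, and on $Z$ because $C(0)=-1$.

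In case (b), we have $\Phi(0)<0$, and we let $f_0$ be the Minkowski functional of $\{\Phi\le0\}$. Then $\nabla^2f_0(z)$ is positive definite on $z^\perp$ for all $z\ne0$, and $\nabla f_0(Z)=S$ because $C(0)=1$. Regard $\tilde S$ as a map on $\mathcal Z$, and let $\pi$ be the nearest point projection onto $\mathcal Z$. Near the cone over $\mathcal Z$, put $\varphi(z):=\langle\tilde S(\pi(|Z|z/|z|)),z\rangle$, and extend it as before. Since $\tilde C(s)$ is stationary at $\omega=\omega'$, all derivatives of $\tilde S$ are orthogonal to $Z$. Hence $\nabla\varphi(Z)=\tilde S$.

\emph{Step 3. The integrand at infinity.} In case (b), set $\mu:=3$. Choose $\psi$ with $\psi'(a)=-a^{1-\mu}$, and put $F_\infty:=f_0+\psi\circ\varphi$. Then $\nabla F_\infty(aZ)$ has the required form, and
\[
\langle\nabla^2F_\infty\xi,\xi\rangle=(\mu-1)\varphi^{-\mu}\langle\nabla\varphi,\xi\rangle^2+\big\langle(\nabla^2f_0-\varphi^{1-\mu}\nabla^2\varphi)\xi_z^\perp,\xi_z^\perp\big\rangle .
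\]
Here $\nabla^2f_0$ is homogeneous of degree $-1$, whereas $\varphi^{1-\mu}\nabla^2\varphi$ is homogeneous of degree $-\mu<-1$. By \eqref{eq:alt} and compactness of the unit sphere, there is $R_0$ such that the last term is at least $c^{-1}|z|^{-\mu}|\xi_z^\perp|^2$ for $|z|\ge R_0$. In case (b) it is comparable to $|z|^{-1}|\xi_z^\perp|^2$. Since $\langle\nabla\varphi,z\rangle=\varphi$ is comparable to $|z|$, we have $|\xi|^2\le c(\langle\nabla\varphi,\xi\rangle^2+|\xi_z^\perp|^2)$. So $F_\infty$ satisfies the asserted Hessian bounds for $|z|\ge R_0$.

\emph{Step 4. Completion near the origin.} Since $\psi(a)=o(a)$ as $a\to\infty$, we can choose $g(z):=c_2+c_3\sqrt{1+|z|^2}$ with $c_2,c_3>0$ such that $g>F_\infty+1$ for $R_0\le|z|\le2R_0$, and $g<F_\infty-1$ for large $|z|$. With $\psi_0$ the mollifier from Step~2, define $f:=g$ for $|z|\le2R_0$ and
\[
f:=\tfrac12\big(F_\infty+g+(|\cdot|*\psi_0)(F_\infty-g)\big)\qquad\text{for }|z|\ge R_0 .
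\]
The two definitions agree on the overlap. The function $f$ is smooth, has positive definite Hessian, satisfies $f\ge g$, and equals $F_\infty$ for large $|z|$. It therefore has all the asserted properties.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
(a) Let $m:=\min\{2,\alpha(\mu-1)\}$ and $\mu':=1+m/\alpha\le\mu$. Our assumptions give $\beta=m+n-\alpha>2$. For $\tau\in(0,1)$ we define maps into $\R^{N\times n}$ by stacking rows:
\[
Z:=(Z_1,Z_3),\qquad S:=\frac{(-S_1^m,\tau S_3^m)}{(1-\tau)\beta}.
\]
Let $\ell(z)$ be the trace of the first block of $z$, divided by $n-\alpha$, so that $\ell\circ Z=1$. By Lemma~\ref{lem:pair} and $m\le2$, we have $C(0)=-1$ and
\[
C(s)\le-1-\frac{\tau(n+2)(\beta-2)-(1-\tau)\alpha m}{(n-1)(1-\tau)\beta}\,s .
\]
For $\tau$ close to $1$, the fraction is positive. Proposition~\ref{prop:int}(a) then gives an integrand $f$ which is $\mu'$-elliptic, and hence $\mu$-elliptic. For large $a$, let
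\[
u(x):=a|x|^{1-\alpha}(Y_1,Y_3)\big(x/|x|\big).
\]
Then $u\in\W^{1,1}(\B_1;\R^N)$ because $\alpha<n$, and $\nabla f(\nabla u)=\nabla\ell+a^{1-\mu'}|x|^mS$ in $\B_1\setminus\{0\}$. This field is bounded and, by \eqref{eq:div}, divergence-free off the origin. As $n\ge2$, it is divergence-free in $\B_1$. By convexity, $u$ is minimal with respect to smooth, compactly supported perturbations.

Now let $v-u\in\BV$ have compact support in $U\Subset\B_1$, and let $(\cdot)_\delta$ denote mollification. For small $\delta$, \eqref{eq:coerc} gives
\[
\int_Uf(\nabla u)\le\int_Uf\big(\nabla u+\nabla(v-u)_\delta\big)\le\int_Uf(\nabla v_\delta)+\Gamma\int_U|\nabla u-\nabla u_\delta| .
\]
By Jensen's inequality, and since $v=u\in\W^{1,1}$ near $\partial U$, the upper limit of the right-hand side is at most $f(\D v)(U)$. Thus $u$ is a local $\BV$-minimizer.

(b) Take
\[
Z:=(0,Z_3),\qquad S:=\frac{(0,S_3^0)}{n-\alpha},\qquad\tilde S:=\frac{(0,S_3^{2\alpha})}{n+\alpha}.
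\]
Since $n-\alpha>2$, Lemma~\ref{lem:pair} shows that Proposition~\ref{prop:int}(b) applies. For large $a$, the map $u:=a|x|^{1-\alpha}(0,Y_3)$ has the bounded, divergence-free stress $S-a^{-2}|x|^{2\alpha}\tilde S$ in $\B_1$. We conclude as in (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BD}]
Let $k\ge2$ and $n\ge\binom{k+2}3$. Consider one of the examples above in dimension $k$, and write $u=(u',u'')$, $Z=(Z',Z'')$ and $S=(S',S'')$ for its two blocks. With $x'=(x_1,\dots,x_k)$, put $\mathbf u(x):=(u'(x'),u''(x'),0)\in\R^n$ and
\[
\mathbf Z:=\begin{pmatrix}Z'&\frac12Z''^\top&0\\\frac12Z''&0&0\\0&0&0\end{pmatrix},\qquad
\mathbf S:=\begin{pmatrix}S'&S''^\top&0\\S''&0&0\\0&0&0\end{pmatrix}.
\]
In case (b), define $\tilde{\mathbf S}$ in the same way as $\mathbf S$. Since $Z'$ and $S'$ are symmetric, these maps take values in $\R^{n\times n}_{\sym}$, and
\[
\varepsilon(\mathbf u)=a|x'|^{-\alpha}\mathbf Z,\qquad\langle\mathbf S(\omega),\mathbf Z(\omega')\rangle=\langle S(\omega),Z(\omega')\rangle .
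\]
Hence Proposition~\ref{prop:int} applies with $V=\R^{n\times n}_{\sym}$, where $\ell=\tr/(k-\alpha)$ in case (a). The resulting stress is bounded and depends only on $x'$. Its divergence involves only its first $k$ columns, and so it vanishes off $\{x'=0\}$ by \eqref{eq:div}. This set has codimension at least two, and is therefore removable. As before, $\mathbf u$ is a local $\BD$-minimizer in $\B_1$.

For $k=2$ and $\mu>2$, every $\alpha\in(0,2)$ is admissible. Choosing $\max\{1,2/q\}<\alpha<2$ proves the first assertion. For the second, take $k=3$ and $\alpha>1$ with $(2-\mu)\alpha<1$ and $\alpha<3$. For the third, take case (b) with $k=4$ and $1<\alpha<2$.
\end{proof}

\section{Appendix}

\subsection{A convex extension lemma}
The following is a special case of \cite[Lem.~2.1]{MS}, up to the value of the constant. We include a short proof.

\begin{lemma}\label{lem:ext}
Let $\mathcal Z\subset V$ be a compact smooth submanifold without boundary. Let $\xi\colon\mathcal Z\to V$ be smooth, with $\langle\xi(y),y-y'\rangle\ge c_0|y-y'|^2$ for some $c_0>0$ and all $y,y'\in\mathcal Z$. Then there is $\Phi\in\C^\infty(V)$ with $\nabla^2\Phi\ge\frac{c_0}2\mathrm{Id}$ such that $\Phi=0$ and $\nabla\Phi=\xi$ on $\mathcal Z$.
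\end{lemma}

\begin{proof}
Put
\[
\Phi_1(z):=\max_{y\in\mathcal Z}\Big(\langle\xi(y),z-y\rangle+\frac{c_0}2|z-y|^2\Big).
\]
Then $\Phi_1-\frac{c_0}2|\cdot|^2$ is convex. For $z\in\mathcal Z$, the bracket is at most $-\frac{c_0}2|z-y|^2$, so its maximum is attained only at $y=z$ and is non-degenerate. By the implicit function theorem, $\Phi_1$ is smooth in a neighbourhood $\mathcal U$ of $\mathcal Z$, with $\Phi_1=0$ and $\nabla\Phi_1=\xi$ on $\mathcal Z$. Let $\eta\in\C_c^\infty(\mathcal U)$ equal $1$ near $\mathcal Z$. The mollifications $(\Phi_1)_\delta$ have Hessian at least $c_0\mathrm{Id}$, and they converge to $\Phi_1$ in $\C^2$ on the support of $\eta$. For small $\delta$, we may thus take $\Phi:=(\Phi_1)_\delta+\eta(\Phi_1-(\Phi_1)_\delta)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:pair}}\label{sec:pair}
Write $Y=Y_d$ and $P=P_d$, and let a prime on $Y$ indicate evaluation at $\omega'$. Differentiating $Y\cdot Y'=P(t)$ on the sphere, we get
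\begin{gather*}
\langle Y\otimes\omega,Y'\otimes\omega'\rangle=tP,\qquad
\langle Y\otimes\omega,\nabla_{\Sp}Y'\rangle=\langle\nabla_{\Sp}Y,Y'\otimes\omega'\rangle=sP',\\
\langle\nabla_{\Sp}Y,\nabla_{\Sp}Y'\rangle=(n-1-s)P'-stP'' .
\end{gather*}
With $b:=(m+n-1)/(d(d+n-2))$, the pairing therefore equals
\[
(1-\alpha)tP+\big(1+(1-\alpha)b\big)sP'+b\big((n-1-s)P'-stP''\big).
\]
For $d=1$, this is $\beta+\alpha(1-b)s$, as claimed. For $d=3$, we insert
\begin{gather*}
(n-1)tP=n-1-(2n+1)s+(n+2)s^2,\\
(n-1)P'=3(n+1)-3(n+2)s,\qquad(n-1)tP''=6(n+2)(1-s).
\end{gather*}
Using $3(n+1)b=m+n-1$, the coefficients of $1$, $s$ and $s^2$ in $n-1$ times the pairing are
\[
(n-1)\beta,\qquad-\alpha m-(n+2)(\beta-2),\qquad(n+2)(2+\alpha)(3b-1).
\]
Since $3b-1=(m-2)/(n+1)$, the lemma follows. \qed

\end{document}
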